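\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{defn}[subsection]{Definition}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corll}[subsection]{Corollary}
\newtheorem{ex}[subsection]{Example}
\newenvironment{proof}{\noindent{\em Proof.}}{~$\square$\medskip}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\dbar}{\bar\partial}

\begin{document}

\title{\Large\sc The Dolbeault Lemma, Sheaf Cohomology, and Flat $\dbar$-Connections on Nuclear Complex Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Dolbeault lemma for smooth forms of every bidegree on nuclear Fr\'echet spaces and on their duals. This gives the Dolbeault isomorphism on smooth loop spaces. We then solve the $\dbar$-equation in all higher degrees on pseudoconvex domains in duals of nuclear Fr\'echet spaces, and integrate flat $\dbar$-connections over any nuclear space.
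\end{abstract}

\section{Introduction}

The cohomology of a holomorphic vector bundle on a finite-dimensional complex manifold can be computed either by \v Cech cochains or by smooth differential forms. The two answers agree because of the Dolbeault lemma: a $\dbar$-closed form of positive antiholomorphic degree is locally $\dbar$-exact. We ask whether this remains true for manifolds modelled on nuclear spaces. The basic example is the space $C^\infty(S^1,M)$ of smooth loops in a complex manifold $M$.

The Dolbeault complex of an infinite-dimensional manifold was studied systematically by L.~Lempert \cite{L1}. There are two reasons to doubt its local exactness. First, it fails on some Banach spaces, as I.~Patyi showed \cite{P}. The positive results for Banach spaces include the case of real-analytic forms \cite{L1} and that of $(0,1)$-forms on $\ell^1$ \cite{L2}. Second, there are nuclear Fr\'echet spaces on which the equation $\dbar u=f$ is not globally solvable even for $(0,1)$-forms. Such examples are due to S.~Dineen and to R.~Meise and D.~Vogt (see \cite{MV1}).

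In degree one, nuclearity has long been known to help. P.~Raboin \cite{R} solved the equation along a smaller subspace of a Hilbert space. J.-F.~Colombeau and B.~Perrot \cite{CP} solved it on pseudoconvex domains in DFN spaces, that is, in strong duals of nuclear Fr\'echet spaces. Degree one is special, because a locally bounded solution is automatically smooth. No such regularity is available in higher degrees. Forms of type $(0,2)$ on DFN spaces were studied by R.~Soraggi \cite{S}. To our knowledge, local exactness in all degrees has remained open, in particular for the space $C^\infty(S^1)$. So has the Dolbeault isomorphism for smooth loop spaces, although their Dolbeault groups have been studied in their own right \cite{LZ}.

Our main result, Theorem \ref{main}, is the Dolbeault lemma in every bidegree on every nuclear space with a countable network. This class contains all nuclear Fr\'echet spaces, all DFN spaces, and the spaces of test functions and distributions. No basis, growth condition or analyticity is assumed. The Dolbeault isomorphism with coefficients in a holomorphic bundle of finite rank follows (Theorem \ref{iso}).

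The difficulty is that each derivative of a smooth form is controlled by its own seminorm, on its own neighbourhood. Passing to one Banach completion retains only finitely many derivatives. We overcome this with a sequence of mollifiers which live in finer and finer completions. They connect a closed form, by a chain homotopy converging in $C^\infty$ on a fixed neighbourhood, to a form controlled by a single seminorm. For such a form the classical induction on the number of variables can be carried out with estimates independent of that number.

The same argument works near suitable compact sets. This allows us to extend the theorem of Colombeau and Perrot to all degrees (Theorem \ref{global}). Finally, we treat the nonlinear counterpart of the problem and extend the Koszul--Malgrange theorem \cite{KM} to bundles of finite rank over arbitrary nuclear spaces (Theorem \ref{flat}).

Several ingredients are classical. Regularization by a chain homotopy is due to de Rham \cite{dR}. That convolution with a measure on a large space smooths along a smaller one is familiar from the work of L.~Gross \cite{G}. Gaussian measures were applied to $\dbar$ by C.~Henrich \cite{He} and by Raboin, and the use of H\"ormander's estimates with constants independent of dimension also appears in \cite{R}.

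\section{Smooth Forms on Nuclear Spaces}

This section fixes the terminology and separates two notions of smoothness which coincide in finite dimensions.

Let $E$ be a complex Hausdorff locally convex space. All seminorms are assumed continuous. For a seminorm $p$, we write $B_p(x,r)$ for the open ball, $E_p$ for the completion of $E/\ker p$, and $\kappa_p:E\to E_p$ for the canonical map. If $p\le p'$, there is a natural contraction $E_{p'}\to E_p$, which we omit from the notation.

A function on an open set $U\subset E$ is {\em smooth} if all its iterated real directional derivatives exist and are jointly continuous in the point and the directions. A smooth $(0,q)$-form is a smooth function $f(x;v_1,\dots,v_q)$ on $U\times E^q$ which is alternating and conjugate-linear in the $v_i$. With $\bar D_v=\frac12(D_v+iD_{iv})$ acting on the variable $x$, put
$$
\dbar f(x;v_0,\dots,v_q)=\sum_i(-1)^i\bar D_{v_i}f(x;v_0,\dots,\widehat{v_i},\dots,v_q).
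$$
If $\iota_y$ denotes insertion of a constant vector $y$ as the first argument, then
\begin{equation}\label{cartan}
\dbar\,\iota_y+\iota_y\,\dbar=\bar D_y .
\end{equation}
An $(s,q)$-form has $s$ further arguments, in which it is alternating and complex-linear. Up to the sign $(-1)^s$, the operator $\dbar$ is given by the same formula with these arguments held fixed.

For a $(0,q)$-form $f$, we regard the derivative $D^jf(x)$ as a real multilinear form in $j+q$ vectors.

\begin{defn}
(i) A form $f$ is {\em $(k,p)$-bounded} on a set $V$ if, for some constant $C$,
$$
|D^jf(x;v_1,\dots,v_{j+q})|\le C\,p(v_1)\cdots p(v_{j+q})\qquad(x\in V,\ 0\le j\le k).
$$
(ii) A form is {\em $p$-uniform} near a compact set $K$ if it is defined on $K+B_p(0,1)$ and is $(k,p)$-bounded there for every $k$.
\end{defn}

\begin{lemma}\label{ext}
Let $f$ be a form on $U$ whose restrictions to finite-dimensional subspaces are smooth.

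(i) If $f$ is $(k+1,p)$-bounded on a $p$-ball, then it is there the pull-back of a unique $C^k$ form on the corresponding ball in $E_p$. The derivatives of this form up to order $k$ are bounded and Lipschitz.

(ii) The form $f$ is smooth if and only if, for every $x\in U$ and every $k$, there is a seminorm $p$ such that $f$ is $(k,p)$-bounded on $B_p(x,1)\subset U$.
\end{lemma}

\begin{proof}
(i) By the mean value theorem, $x\mapsto D^jf(x)$ is $p$-Lipschitz for $j\le k$, as a map into the Banach space of bounded multilinear forms. For $j<k$, Taylor's formula gives
$$
\|D^jf(x+v)-D^jf(x)-D_vD^jf(x)\|\le Cp(v)^2 .
$$
Both estimates pass to the completion.

(ii) Sufficiency follows from (i). Necessity follows from multilinearity and the continuity of $D^jf$ at $(x;0,\dots,0)$.
\end{proof}

Extensions from different balls agree on overlaps, by density. For $k\ge1$, the extension of a closed form is closed.

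The seminorm in (ii) depends on $k$ in an essential way, even on the model of loop spaces.

\begin{ex}\rm
Let $E$ be the space of rapidly decreasing sequences, which is isomorphic to $C^\infty(S^1)$. Split the positive integers into infinite sets $J_1,J_2,\dots$ and put
$$
h(x)=\sum_m\sum_{j\in J_m}j^{-m^2-2}\cos(j^m\,{\rm Re}\,x_j).
$$
This function is smooth, because $mk-m^2\le k^2/4$. For even $k$ and $j\in J_m$, its $k$-th derivative at $0$ along the $j$-th basis vector has modulus $j^{mk-m^2-2}$. If $h$ were uniform near $0$ for a multiple of the seminorm $\sup_jj^a|x_j|$, we would have $mk-m^2-2\le ak$ for all $m$ and all even $k$. This is impossible.
\end{ex}

Nuclearity will be used through the following lemma, which is proved in the Appendix.

\begin{lemma}\label{fact}
Let $E$ be nuclear, $p$ a seminorm and $\varepsilon>0$. There are a continuous linear map $L:E\to\ell^1$ and vectors $a_j\in E$ with $\sum p(a_j)\le\varepsilon$ such that
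$$
\kappa_p=AL,\qquad\mbox{where}\quad A:\ell^\infty\to E_p,\quad Az=\sum_j z_j\,\kappa_p(a_j).
$$
\end{lemma}

We call $\kappa_p=AL$ a {\em factorization of size $\varepsilon$}. Note that $\|Az\|\le\varepsilon\|z\|_\infty$.

A {\em countable network} in a topological space is a countable family of subsets such that every open set is a union of some of them. Having one is preserved by subspaces, countable products and countable unions, and it implies the Lindel\"of property. Nuclear Fr\'echet spaces have a countable network, being separable and metrizable. DFN spaces and spaces of test functions are countable unions of separable metrizable subspaces. Spaces of distributions embed in countable products of DFN spaces.

\section{The Dolbeault Lemma}

\begin{theo}\label{main}
Let $E$ be a nuclear space with a countable network. Let $f$ be a smooth $\dbar$-closed $(s,q)$-form on an open set $U\subset E$, with $q\ge1$. Then every point of $U$ has a neighbourhood on which $f=\dbar u$ for a smooth $(s,q-1)$-form $u$.
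\end{theo}

It suffices to consider $s=0$. Indeed, an $(s,q)$-form $f(x;w;v)$ is holomorphic in $w\in E^s$, so it defines a closed $(0,q)$-form on $U\times E^s$. Suppose $u$ is a primitive of the latter on the product of an open set $V\subset U$ and a neighbourhood of $0\in E^s$. Then
$$
\frac{\partial^s}{\partial\tau_1\cdots\partial\tau_s}\Big|_{\tau=0}\,
u\big((x,\tau_1w_1,\dots,\tau_sw_s);(v_1,0),\dots,(v_{q-1},0)\big)
$$
is smooth and complex multilinear in $w$. After antisymmetrization in $w$ it is, up to sign, a primitive of $f$ on $V$.

The proof for $s=0$ has three steps. We show that near a compact set every closed form is cohomologous to a uniform one. Next we solve the $\dbar$-equation on polydiscs, with bounds independent of their dimension. Letting the dimension grow, we then find primitives of uniform forms.

\subsection{\sc Regularization}

Fix a smooth rotation-invariant probability density $\rho$ with compact support in the open unit disc. Let $Z=(Z_1,Z_2,\dots)$ be a sequence of independent random variables with density $\rho$. Expectation is denoted by $\EE$.

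\begin{lemma}\label{smooth}
Let $\kappa_p=AL$ be a factorization and $V\subset E$ an open set. Let $h$ be a bounded continuous function on $\{\kappa_px+Az:\ x\in V,\ \|z\|_\infty<2\}$. Then $\varphi(x)=\EE\,h(\kappa_px+AZ)$ is smooth on $V$, and
$$
|D^k\varphi(x;v_1,\dots,v_k)|\le C_k\sup|h|\;\|Lv_1\|_1\cdots\|Lv_k\|_1 ,
$$
where $C_k$ depends only on $k$ and $\rho$.
\end{lemma}

\begin{proof}
Fix $x\in V$. The function $\psi(z)=\EE\,h(\kappa_px+A(z+Z))$ is continuous on the open unit ball of $\ell^1$. Its restriction to the span of the first $n$ basis vectors is the convolution of a function bounded by $\sup|h|$ with $\rho^{\otimes n}$.

A partial derivative of order $k$ affects at most $k$ factors of $\rho^{\otimes n}$, and the other factors have integral one. So every such derivative of $\psi$ is bounded by a constant times $\sup|h|$, independently of $n$. The norm of a multilinear form on $\ell^1$ is controlled by its values on the real basis vectors. By Lemma \ref{ext}(i), applied to finitely supported sequences, $\psi$ is smooth on the ball and $\|D^k\psi\|\le C_k\sup|h|$. It remains to note that $\varphi(x+v)=\psi(Lv)$ for $v$ near $0$.
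\end{proof}

\begin{prop}\label{reg}
Let $E$ be nuclear, $U\subset E$ open and Lindel\"of, and $K\subset U$ compact. Let $f$ be a smooth closed $(0,q)$-form on $U$, with $q\ge1$. Then, on a neighbourhood of $K$,
$$
f=g+\dbar u,
$$
where $u$ is smooth and $g$ is closed and $p$-uniform near $K$ for some seminorm $p$.
\end{prop}

\begin{proof}
We first choose seminorms $p_0\le p_1\le\cdots$ with two properties:
\begin{itemize}
\item[(a)] $f$ is $(2,p_0)$-bounded on $K+B_{p_0}(0,2)\subset U$;
\item[(b)] for every $x\in U$ and every $k$, there is an $m$ such that $f$ is $(k,p_m)$-bounded on $B_{p_m}(x,2)\subset U$.
\end{itemize}
For (a), cover $K$ by finitely many balls $B_r(y,\frac12)$ such that $f$ is $(2,r)$-bounded on $B_r(y,1)$. Take $p_0\ge4r$ for all these seminorms $r$. For (b), use the Lindel\"of property to choose a countable cover of $U$ of the same kind for each $k$. Enumerate all the seminorms $r$ that occur, and take $p_n\ge4r$ for the first $n$ of them.

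By (a) and Lemma \ref{ext}, $f$ extends to a closed $C^1$ form $\hat f$ on the open $2$-neighbourhood of $\kappa_{p_0}(K)$ in $E_{p_0}$. This form and its first derivative are bounded. Put $V=K+B_{p_0}(0,1)$.

For each $n\ge0$, choose a factorization $\kappa_{p_n}=A_nL_n$ of size $2^{-n-2}$. Take independent copies $Z^{(n)}$ of $Z$, and define random vectors in $E_{p_n}$ by
$$
Y_n=A_nZ^{(n)},\qquad S_n=\sum_{m\ge n}Y_m .
$$
Their norms in $E_{p_n}$ are at most $2^{-n-2}$ and $2^{-n-1}$, respectively. Define forms on $V$ by
\begin{align*}
f_n(x)&=\EE\,\hat f(x+S_n),\\
u_n(x)&=-\frac1\pi\int_{|\tau|<1}\EE\,(\iota_{Y_n}\hat f)(x+S_{n+1}+\tau Y_n)\,\frac{d^2\tau}{\tau}.
\end{align*}
Here $d^2\tau$ is area measure, and points and vectors are mapped to $E_{p_0}$ before $\hat f$ is evaluated.

{\em Each term is smooth.} Fix the vector arguments. Apply Lemma \ref{smooth} to the average over $Y_n$ in $f_n$, and to the average over $Y_{n+1}$ in $u_n$. In each case the remaining integrals make up the function $h$. It is defined on the required set, since the total displacement from $x$ is at most $3/4$. It is bounded by a constant times the product of the $p_0$-seminorms of the vector arguments. Hence $f_n$ and $u_n$ are smooth on $V$, by Lemma \ref{ext}(ii). Moreover, $f_0$ is $p$-uniform near $K$ for $p(x)=p_0(x)+\|L_0x\|_1$.

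{\em The terms form a chain homotopy.} Apply the Cauchy--Pompeiu formula
$$
\phi(0)=\frac1{2\pi}\int_0^{2\pi}\phi(e^{i\theta})\,d\theta-\frac1\pi\int_{|\tau|<1}\frac{\partial\phi}{\partial\bar\tau}\,\frac{d^2\tau}\tau
$$
to $\phi(\tau)=\hat f(x+S_{n+1}+\tau Y_n)$. By (\ref{cartan}), $\partial\phi/\partial\bar\tau$ is the value of $\dbar\,\iota_{Y_n}\hat f$ at the same point. The vector $e^{i\theta}Y_n$ has the same law as $Y_n$ and is independent of $S_{n+1}$. Taking expectations, we get
\begin{equation}\label{step}
f_{n+1}=f_n+\dbar u_n .
\end{equation}

{\em The series $\sum u_n$ converges with all derivatives.} Fix $x_0\in V$ and $k$. By (b), there is an $m$ such that $f$ is $(k+1,p_m)$-bounded on $B_{p_m}(x_0,2)$. Let $\tilde f$ be its $C^k$ extension to the corresponding ball in $E_{p_m}$. By density, $\tilde f$ agrees with the pull-back of $\hat f$ wherever both are defined.

For $n\ge m$, the vector $S_{n+1}+\tau Y_n$ has norm at most $1/2$ in $E_{p_m}$. So on $V\cap B_{p_m}(x_0,1)$ we may replace $\hat f$ by $\tilde f$ in the formula for $u_n$, and let the derivatives fall on $\tilde f$. The inserted vector $Y_n$ has norm at most $2^{-n-2}$. Thus $u_n$ is $(k,p_m)$-bounded there with constant $C2^{-n}$, where $C$ does not depend on $n$. The tail $\sum_{n\ge m}u_n$ therefore converges with $k$ derivatives near $x_0$. The finitely many remaining terms are smooth. Since $x_0$ and $k$ are arbitrary, $u=\sum u_n$ is smooth on $V$ and can be differentiated term by term.

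Finally, $f_n\to f$ pointwise, because $\hat f$ is continuous. Summing (\ref{step}) gives $f=f_0+\dbar u$, and we take $g=f_0$.
\end{proof}

\subsection{\sc Polydiscs of growing dimension}

Write $\Delta_r$ for the disc of radius $r$ centred at $0$, and put
$$
{\mathbb B}^n=\{z\in\CC^n:\ |z_1|+\dots+|z_n|<1/2\}.
$$
For use in Section \ref{DFN}, we include an extra factor: a bounded pseudoconvex open set $D\subset\CC^N$ with coordinates $w$. For Theorem \ref{main} it is enough to take $N=0$.

\begin{lemma}\label{poly}
Let $G$ be a smooth closed $(0,q)$-form on $D\times\Delta_3^n$, with $q\ge1$. Let $\lambda_j\ge0$ satisfy $\sum\lambda_j\le1$. Suppose that, for each $k$, the partial derivatives of order at most $k$ of every coefficient of $G$ are bounded by $M_k$, and by $M_k\lambda_j$ if the corresponding monomial contains $d\bar z_j$.

Then $G=\dbar H$ on $D\times{\mathbb B}^n$ for a smooth form $H$ with the following property. For each $k$ and $D'\Subset D$, the partial derivatives of order at most $k$ of the coefficients of $H$ are bounded on $D'\times{\mathbb B}^n$ by a constant depending only on $k,q,D,D'$ and the sequence $(M_l)$.
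\end{lemma}

\begin{proof}
Let $\chi(\zeta)$ be a smooth non-increasing function of $|\zeta|$, equal to $1$ for $|\zeta|\le1$ and to $0$ for $|\zeta|\ge2$. Then $\mu=-(\pi\zeta)^{-1}\,\partial\chi/\partial\bar\zeta$ is a probability density supported in $1\le|\zeta|\le2$. For $\phi$ smooth on $\Delta_3$ and $z\in\Delta_1$, put
$$
T\phi(z)=\frac1\pi\int\frac{\chi(\zeta)\phi(\zeta)}{z-\zeta}\,d^2\zeta,\qquad
P\phi(z)=\int\frac{\zeta}{\zeta-z}\,\phi(\zeta)\mu(\zeta)\,d^2\zeta .
$$
The function $P\phi$ is holomorphic. Since $1/\pi z$ is a fundamental solution of $\partial/\partial\bar z$, we have on $\Delta_1$
\begin{equation}\label{one}
\frac{\partial}{\partial\bar z}T\phi=\phi,\qquad \phi=T\frac{\partial\phi}{\partial\bar z}+P\phi .
\end{equation}

Let $T_j$ and $P_j$ be these operators in the variable $z_j$. Write a form as $d\bar z_j\wedge G'+G''$, where $G'$ and $G''$ do not contain $d\bar z_j$. Define $h_j$ and $\Pi_j$ by sending it to $T_jG'$ and $P_jG''$, respectively. By (\ref{one}), where $|z_j|<1$ we have
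$$
{\rm id}-\Pi_j=\dbar h_j+h_j\dbar,\qquad \dbar\,\Pi_j=\Pi_j\dbar .
$$
Thus $G_j=\Pi_j\cdots\Pi_1G$ is a closed form on $D\times\Delta_1^j\times\Delta_3^{n-j}$. With $G_0=G$, we obtain
\begin{equation}\label{tele}
G=\dbar\sum_{j=1}^nh_jG_{j-1}+G_n\qquad\mbox{on }D\times\Delta_1^n .
\end{equation}

We estimate the sum. For $|z|\le1/2$ and $|\zeta|\ge1$,
$$
\Big|\frac{\partial^a}{\partial z^a}\,\frac{\zeta}{\zeta-z}\Big|\le\frac{2^aa!}{1-|z|}\le2^aa!\,e^{2|z|}.
$$
Consequently, on ${\mathbb B}^n$, a partial derivative of order at most $k$ of a product of these kernels in distinct variables is bounded by $2^kk!\,e$, however many factors there are. The operator $T$ is bounded in $C^k$ norms, because derivatives can be moved onto $\chi\phi$.

Each nonzero coefficient of $h_jG_{j-1}$ is obtained by applying $\pm T_jP_{j-1}\cdots P_1$ to one coefficient of $G$ whose monomial contains $d\bar z_j$. Its derivatives up to order $k$ are therefore bounded by $C_kM_k\lambda_j$. Summation over $j$ gives the required bound for the sum in (\ref{tele}). In the same way, the derivatives of the coefficients of $G_n$ up to order $k$ are bounded by $C_kM_k$.

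The form $G_n$ contains no $d\bar z_j$ and is holomorphic in $z$. It is thus a holomorphic family of closed $(0,q)$-forms on $D$, and it vanishes if $q>N$. By H\"ormander's theorem \cite{Ho}, a closed $L^2$ form $R$ of type $(0,q)$ on $D$ has a primitive $SR$ of least $L^2$ norm, and $S$ is a bounded linear operator. The formal adjoint of $\dbar$ annihilates $SR$. Interior elliptic estimates therefore give
$$
\|SR\|_{C^k(D')}\le C\|R\|_{C^{k+2}(D)} .
$$
Apply $S$ to $G_n(\cdot,z)$ for each $z$. Since $S$ commutes with derivatives in $z$, the result is smooth and holomorphic in $z$, and satisfies the required bounds. We take $H=\sum_jh_jG_{j-1}+SG_n$.
\end{proof}

\subsection{\sc Primitives of uniform forms}

\begin{prop}\label{unif}
Let $g$ be a closed $(0,q)$-form, $q\ge1$, which is $p$-uniform near a compact set $K$ in a nuclear space $E$. Fix a factorization $\kappa_p=AL$ of size $1/4$. Let $Q$ be a continuous linear map from $E$ to a finite-dimensional subspace $F\subset E$. Let $D\subset K$ be a pseudoconvex open subset of $F$. Then $g$ has a smooth primitive on
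$$
W=\{x\in E:\ Qx\in D,\ \ \|L(x-Qx)\|_1<1/2\}.
$$
\end{prop}

\begin{proof}
Note that $W\subset K+B_p(0,1)$. By Lemma \ref{ext}, $g$ extends to a closed form $\hat g$ on the open $1$-neighbourhood of $\kappa_p(K)$ in $E_p$, with every derivative bounded. Let $G$ be the pull-back of $\hat g$ by
$$
\Psi(w,z)=\kappa_pw+Az,\qquad w\in D,\quad\|z\|_\infty<3 .
$$
A coefficient of $G$ containing $d\bar z_j$ is a value of $\hat g$ with $\kappa_p(a_j)$ among its arguments. Hence the restrictions of $G$ to $D\times\Delta_3^n$ satisfy the hypotheses of Lemma \ref{poly}, with $\lambda_j=p(a_j)$ and with $M_k$ independent of $n$. Let $H_n$ be the resulting primitives.

By the Arzel\`a--Ascoli theorem and a diagonal argument, a subsequence of the $H_n$ converges in $C^\infty$ on each $D\times{\mathbb B}^m$. The limits define a form $H$ for finitely supported $z$. Its coefficients obey the bounds of Lemma \ref{poly}. Thus, over every $D'\Subset D$, each derivative of $H$ is bounded with respect to the norm $|w|+\|z\|_1$. By Lemma \ref{ext}(i), $H$ extends to a smooth form on $D\times\{z\in\ell^1:\|z\|_1<1/2\}$. There $\dbar H=G$, by density.

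The continuous linear map $\Phi(x)=(Qx,L(x-Qx))$ sends $W$ into this set and satisfies $\Psi\Phi=\kappa_p$. Therefore $\dbar\,\Phi^*H=\kappa_p^*\hat g=g$ on $W$.
\end{proof}

\noindent{\em Proof of Theorem \ref{main}.} We may assume that $s=0$ and that the point is the origin. Apply Proposition \ref{reg} with $K=\{0\}$, and then Proposition \ref{unif} with $F=D=\{0\}$.~$\square$

\subsection{\sc The Dolbeault isomorphism}

By a {\em nuclear complex manifold} we mean a regular Hausdorff space with a countable holomorphic atlas, whose charts take values in nuclear spaces with countable networks. For a holomorphic vector bundle $\mathcal V$ of finite rank, let $\Omega^s(\mathcal V)$ be the sheaf of holomorphic $\mathcal V$-valued $s$-forms, that is, of smooth $\dbar$-closed $(s,0)$-forms.

\begin{theo}\label{iso}
On a nuclear complex manifold $X$ there are natural isomorphisms
$$
H^q(X,\Omega^s(\mathcal V))\simeq H^{s,q}_{\dbar}(X,\mathcal V)\qquad(s,q\ge0).
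$$
\end{theo}

\begin{proof}
By Theorem \ref{main}, the sheaves of smooth $\mathcal V$-valued $(s,q)$-forms give a resolution of $\Omega^s(\mathcal V)$. By Lemma \ref{part} in the Appendix, $X$ is paracompact and these sheaves are fine. So they are acyclic, and their global sections compute the cohomology.
\end{proof}

\begin{ex}\rm
Let $\Sigma$ be a compact smooth manifold and $M$ a finite-dimensional complex manifold with a countable base. Then $C^\infty(\Sigma,M)$ is a separable metrizable complex manifold. Near a map $\gamma$ it is modelled on the nuclear Fr\'echet space of smooth sections of $\gamma^*TM$. Theorem \ref{iso} applies to it, and in particular to the smooth loop space of $M$.
\end{ex}

\section{Pseudoconvex Domains in DFN Spaces}\label{DFN}

An open subset of $E$ is {\em pseudoconvex} if its intersections with all finite-dimensional subspaces are pseudoconvex. Colombeau and Perrot \cite{CP} proved that every smooth closed $(0,1)$-form on a pseudoconvex open subset of a DFN space has a smooth primitive. We treat the remaining degrees.

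\begin{theo}\label{global}
Let $U$ be a pseudoconvex open subset of a DFN space $E$. For $q\ge2$, every smooth $\dbar$-closed $(s,q)$-form on $U$ has a smooth primitive on $U$.
\end{theo}

The set $U\times E^s$ is again pseudoconvex in a DFN space, so we may assume $s=0$ as before.

\subsection{\sc An exhaustion by compact sets}

We use the standard structure of DFN spaces (see \cite{Col}, \cite{MV2}). The space $E$ is nuclear. It is the union of Hilbert spaces $E_1\subset E_2\subset\cdots$ whose closed unit balls $B_n$ are compact and metrizable in $E$. We may assume $2B_n\subset B_{n+1}$. A subset of $E$ is open if and only if its intersection with each $B_n$ is relatively open.

It follows that, for any sequence of seminorms $r_i$, a sum $\sum c_ir_i$ with sufficiently small $c_i>0$ is continuous. Indeed, it can be made to converge uniformly on each $B_n$. The set $U$ is a countable union of balls, and countably many continuous functionals separate the points of $E$. Hence there is a continuous norm $p_*$ for which $U$ is open. Put
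$$
d(x)=\min\{1,\ {\rm dist}_{p_*}(x,E\setminus U)\},\qquad K_n=\{x\in B_n:\ d(x)\ge2^{-n}\}.
$$
The sets $K_n$ are compact and increase to $U$.

If $F$ is a finite-dimensional subspace, then $-\log d$ is plurisubharmonic on $F\cap U$. To see this, let $\delta(x,v)$ be the supremum of the radii $t$ with $x+\Delta_tv\subset U$. Since $U\cap(F+\CC v)$ is pseudoconvex, $-\log\delta(\cdot,v)$ is plurisubharmonic on $F\cap U$, the value $-\infty$ being allowed. The continuous function $-\log d$ is the supremum of $0$ and of these functions for $p_*(v)=1$.

\begin{lemma}\label{semi}
A smooth closed $(0,q)$-form, $q\ge1$, defined near $K_{n+1}$ has a smooth primitive near $K_n$.
\end{lemma}

\begin{proof}
By Proposition \ref{reg}, we may assume that the form is $p$-uniform near $K_{n+1}$. Fix a factorization $\kappa_p=AL$ of size $1/4$. Choose a continuous Hilbert norm $r$ with $r(x)\ge p_*(x)+\|Lx\|_1$.

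The inclusion of $E_n$ in the completion of $(E,r)$ is compact. Hence $E_n$ has an orthonormal basis $(b_j)$ which is also $r$-orthogonal, with $r(b_j)\to0$ if the basis is infinite. Let $Q$ be the $r$-orthogonal projection of $E$ onto $F={\rm span}(b_1,\dots,b_N)$. On $E_n$ it agrees with the orthogonal projection for the norm of $E_n$. Thus $Q(B_n)\subset B_n$ and, for a suitable $N$,
$$
r(x-Qx)<2^{-n-1}\qquad(x\in B_n).
$$
The set
$$
D=\{y\in F\cap U:\ \|y\|_{E_n}<2,\ \ d(y)>2^{-n-1}\}
$$
is pseudoconvex and lies in $K_{n+1}$. Since $d$ is $1$-Lipschitz for $p_*$, every $x\in K_n$ satisfies $Qx\in D$. It also satisfies $\|L(x-Qx)\|_1<1/2$. So the open set $W$ of Proposition \ref{unif} contains $K_n$.
\end{proof}

\noindent{\em Proof of Theorem \ref{global}.} Let $f$ be the given form. We construct primitives $u_n$ of $f$ near $K_{n+1}$ such that $u_{n+1}=u_n$ near $K_n$. Lemma \ref{semi} gives $u_1$.

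Given $u_n$, let $u'$ be any primitive near $K_{n+2}$. The form $u'-u_n$ is closed near $K_{n+1}$ and has degree $q-1\ge1$. By Lemma \ref{semi}, it equals $\dbar v$ near $K_n$. Lemma \ref{part} provides a smooth function $\theta$ which equals $1$ near $K_n$ and is supported in the domain of $v$. Put $u_{n+1}=u'-\dbar(\theta v)$.

Let $V_n\subset U$ be an open neighbourhood of $K_n$ on which $u_{n+1}=u_n$. We claim that $W_n=\bigcap_{m\ge n}V_m$ is open. If $x\in W_n\cap B_l$, then the relative neighbourhood $\{y\in B_l:\ d(y)>d(x)/2\}$ lies in $K_m$, and hence in $V_m$, for all large $m$. Only finitely many of the open conditions remain. So $W_n\cap B_l$ is open in $B_l$ for every $l$, which proves the claim.

The sets $W_n\supset K_n$ increase to $U$, and $u_m=u_n$ on $W_n$ for $m\ge n$. These forms glue to a smooth primitive of $f$ on $U$.~$\square$

\begin{corll}
If $U$ is a pseudoconvex open subset of a DFN space, then $H^q(U,\OO)=0$ for all $q\ge1$, and $H^q(U,\OO^*)\simeq H^{q+1}(U,\ZZ)$ for all $q\ge1$.
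\end{corll}

\begin{proof}
The vanishing follows from Theorem \ref{iso}, together with \cite{CP} for $q=1$ and Theorem \ref{global} for $q\ge2$. The exponential sequence gives the second statement.
\end{proof}

\section{Flat $\dbar$-Connections}

Averaging does not preserve the nonlinear equation $\dbar\alpha+\alpha\wedge\alpha=0$, so Proposition \ref{reg} cannot be applied to a connection. On the other hand, the unknown is now a matrix of functions. It is therefore enough to find a continuous solution, and no countability assumption is needed.

\begin{theo}\label{flat}
Let $\alpha$ be a smooth $(0,1)$-form with values in $r\times r$ matrices, defined near $0$ in a nuclear space $E$. If $\dbar\alpha+\alpha\wedge\alpha=0$, then near $0$ there is a smooth $GL_r(\CC)$-valued function $g$ with $\dbar g+\alpha g=0$.
\end{theo}

\begin{proof}
Choose a seminorm $p$ such that, for $x\in B_p(0,1)$,
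$$
\|\alpha(x;v)\|\le p(v),\qquad\|D_w\alpha(x;v)\|\le p(w)p(v).
$$
Let $\varepsilon\le1/8$ be a small positive number, to be fixed below. Choose a factorization $\kappa_p=AL$ and numbers $\lambda_j>0$ with $p(a_j)\le\lambda_j$ and $\sum\lambda_j\le\varepsilon$. Constants denoted by $C$ depend only on $r$.

{\em Solutions on polydiscs.} Pull $\alpha$ back to $\Delta_1^n$ by $z\mapsto\sum_{j\le n}z_ja_j$. We get a form $\sum\alpha_j\,d\bar z_j$ with $\|\alpha_j\|\le\lambda_j$ and $\|\partial\alpha_j/\partial z_i\|\le\lambda_i\lambda_j$. By the finite-dimensional theorem \cite{KM}, it defines a holomorphic structure on the trivial bundle of rank $r$. The standard Hermitian metric has curvature coefficients
$$
\Theta_{ij}=\frac{\partial\alpha_j}{\partial z_i}+\frac{\partial\alpha_i^*}{\partial\bar z_j}+[\alpha_j,\alpha_i^*],
\qquad\|\Theta_{ij}\|\le4\lambda_i\lambda_j .
$$
For vectors $\xi_1,\dots,\xi_n\in\CC^r$, it follows that
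$$
\Big|\sum_{i,j}\langle\Theta_{ij}\xi_i,\xi_j\rangle\Big|\le4\Big(\sum_j\lambda_j|\xi_j|\Big)^2\le\frac12\sum_j\lambda_j|\xi_j|^2 .
$$
Put $\varphi=\sum\lambda_j|z_j|^2$, so that $0\le\varphi\le\varepsilon$. The metric multiplied by $e^{-\varphi}$ has Nakano curvature form at least $\frac12\sum\lambda_j|\xi_j|^2$. The metric multiplied by $e^{\varphi}$ has negative curvature.

The $L^2$ existence theorem for Nakano positive bundles \cite[Ch.~VIII, Theorem 6.1]{De} now says the following. Every bounded closed bundle-valued form $\sum\beta_j\,d\bar z_j$ on $\Delta_1^n$ has a primitive $u$ with
$$
\int|u|^2e^{-\varphi}\le C\int\sum_j\frac{|\beta_j|^2}{\lambda_j}\,e^{-\varphi}.
$$
We normalize Lebesgue measure on $\Delta_1^n$ to have mass one. Apply this theorem to the columns of $(\dbar+\alpha)I=\alpha$, and subtract the primitives from the identity matrix $I$. Do the same for the dual bundle. We obtain smooth matrix functions $g_n$ and $g_n'$ with
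$$
\dbar g_n=-\alpha g_n,\qquad\dbar g'_n=g'_n\alpha,\qquad
\int\big(\|g_n-I\|^2+\|g'_n-I\|^2\big)\le C\varepsilon .
$$

{\em Pointwise bounds.} If $\sigma$ is a column of $g_n$ or a row of $g_n'$, then $|\sigma|^2e^\varphi$ is plurisubharmonic. Apply the mean value inequality on the polydisc centred at $z\in{\mathbb B}^n$ with radii $1-|z_j|$. Since $\prod(1-|z_j|)^{-2}\le e^2$, we get
$$
\|g_n\|\le C,\qquad\|g'_n\|\le C\qquad\mbox{on }{\mathbb B}^n .
$$
The product $g'_ng_n$ is holomorphic and integrable. Its value at $0$ equals its mean, which is within $C\sqrt\varepsilon$ of $I$. Fix $\varepsilon$ so that this distance is at most $1/2$. Then $\|g_n(0)^{-1}\|\le C$.

Let $\|z\|_1<1/4$ and $\|v\|_1=1$. On $\Delta_{1/4}$, the function $\tau\mapsto g_n(z+\tau v)$ is a bounded solution of a linear $\dbar$-equation whose coefficient is uniformly bounded in $C^1$. Interior estimates bound its derivative at $0$. Thus the $g_n$ are uniformly Lipschitz for the $\ell^1$ norm on the balls of radius $1/4$.

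{\em Passage to the limit.} A diagonal subsequence of the $g_n$ converges on the finitely supported points of the ball of radius $1/4$ in $\ell^1$, locally uniformly on each coordinate subspace. The limit extends to a bounded Lipschitz function $g_\infty$ on that ball. Put $g=g_\infty\circ L$. This function is continuous and invertible near $0$.

Approximate $Lx$ and $Lv$ by their truncations. Since $AL=\kappa_p$ and $\alpha$ is $p$-continuous, we obtain
$$
\frac{\partial}{\partial\bar\tau}\,g(x+\tau v)=-\alpha(x+\tau v;v)\,g(x+\tau v)
$$
in the sense of distributions on every complex line. By Fubini's theorem and elliptic regularity, $g$ is a smooth solution of $\dbar g+\alpha g=0$ on every finite-dimensional subspace.

It remains to check smoothness on $E$. Fix a point $x_0$ and $k\ge1$. Choose a seminorm $p'$ such that, on $B_{p'}(x_0,2)$, the function $g$ is defined and bounded and $\alpha$ is $(k+1,p')$-bounded. Let $x\in B_{p'}(x_0,1)$ and $p'(v_i)\le1/k$ for $1\le i\le k$. The function $g(x+\sum\tau_iv_i)$ on $\Delta_1^k$ is then a bounded solution of a linear $\dbar$-system, with coefficients uniformly bounded in $C^{k+1}$. Interior estimates bound its derivatives up to order $k$ at $\tau=0$. So $g$ is $(k,p')$-bounded near $x_0$, and it is smooth by Lemma \ref{ext}(ii).
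\end{proof}

Two invertible solutions differ by a holomorphic matrix function. Hence, over a complex manifold modelled on nuclear spaces, holomorphic vector bundles of finite rank are the same as smooth complex vector bundles of finite rank with a flat $\dbar$-connection.

\appendix
\section*{Appendix}
\stepcounter{section}

We include proofs of two standard facts in the form in which they were used above.

\medskip
\noindent{\em Proof of Lemma \ref{fact}.}
The topology of a nuclear space is defined by Hilbert seminorms. Each of them is dominated by another one such that the map between the completions is Hilbert--Schmidt \cite[Ch.~28]{MV2}. The singular values $\sigma_j$ of a product of four Hilbert--Schmidt operators satisfy $\sum\sigma_j^{1/2}<\infty$. Starting from a Hilbert seminorm which dominates $p$, we therefore get
$$
\kappa_px=\sum_j\sigma_j\,l_j(x)\,b_j ,
$$
where $b_j\in E_p$, $\|b_j\|\le1$, and the functionals $l_j$ are bounded by a single seminorm.

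By density, we can write $b_j=\sum_{m\ge0}4^{-m}\kappa_p(c_{jm})$ with $c_{jm}\in E$ and $p(c_{jm})\le2$. For $t>0$, put
$$
a_{jm}=t\,2^{-m}\sigma_j^{1/2}c_{jm},\qquad (Lx)_{jm}=t^{-1}2^{-m}\sigma_j^{1/2}l_j(x).
$$
Enumerate the pairs $(j,m)$. Then $L$ maps $E$ continuously to $\ell^1$, and $\kappa_p=AL$. For small $t$ we have $\sum p(a_{jm})\le\varepsilon$.~$\square$

\medskip
The next argument goes back to \cite{BF}.

\begin{lemma}\label{part}
Every open cover of a nuclear complex manifold $X$ has a subordinate locally finite smooth partition of unity.
\end{lemma}

\begin{proof}
The square of a Hilbert seminorm is smooth, so each chart carries smooth bump functions with arbitrarily small support. Since $X$ is regular, those with small enough support extend by zero to $X$. By the Lindel\"of property, there are smooth functions $\phi_n\ge0$, each supported in a member of the cover, such that the sets $\{\phi_n>1/2\}$ cover $X$.

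Let $\eta\ge0$ be a smooth function on the real line whose zero set is $[1/2,\infty)$. Put $\psi_n=\phi_n\prod_{i<n}\eta(\phi_i)$. On $\{\phi_i>1/2\}$ all the $\psi_n$ with $n>i$ vanish, so the family is locally finite. If $n$ is the first index with $\phi_n(x)>0$, then $\psi_n(x)>0$. The functions $\psi_n/\sum_m\psi_m$ form the required partition.
\end{proof}

\end{document}
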